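\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Sample}{\textsc{Sample}}

\title{A Subcubic Cutting Plane Method for Unbalanced Convex-Concave Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Given a first-order oracle for a Lipschitz convex-concave function on convex bodies $X\subset\R^n$ and $Y\subset\R^m$ with $m\le n$, we want a pair of strategies with duality gap $\epsilon$. We give a randomized algorithm that makes $\wt O(n^{1.07})$ oracle calls and $\wt O(n^{2.9}m^{0.1}+n^{2.93})$ further operations. Here $\wt O$ hides powers of $\log\kappa$, and $\kappa$ is $n/\epsilon$ times the aspect ratio of the bodies.
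\begin{itemize}
\item At inverse-polynomial accuracy, this is polynomially faster than the $O(n^3\log\kappa)$ bound of [Jiang, Lee, Song and Wong, STOC 2020] whenever $m\le n^{1-c}$ for a constant $c>0$. No smoothness or bilinear structure is assumed.
\item For every $0<\tau\le\min\{c/10,0.07\}$, the running time $\wt O(n^{3-\tau})$ is attained with only $\wt O(n^{1+\tau})$ oracle calls.
\end{itemize}
The best previous methods spend a dense matrix-vector product on every cut. We avoid most of these products by querying Gaussian perturbations of points that we never compute. The analysis combines a cutting plane method that keeps a random fraction of its cuts with an antithetic test that controls the perturbation against all strategies of the opponent at once.
\end{abstract}

\section{Introduction}

A convex-concave game is a problem $\min_{x\in X}\max_{y\in Y}f(x,y)$ in which $f$ is convex in $x$ and concave in $y$. When $f$ is nonsmooth and available only through an oracle, the standard way to reach high accuracy is a cutting plane method. Jiang, Lee, Song and Wong \cite{jlsw} showed that $O(n\log\kappa)$ oracle calls and $O(n^3\log\kappa)$ operations suffice. They conjectured that cubic time is necessary for the underlying feasibility problem, because each cut appears to require a dense matrix-vector product.

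A game carries more information than a separation oracle. It has function values, and convexity relates the answers at different points. \emph{Can this information be used to solve games in less than cubic time?} We show that it can whenever the dimensions of the two players are polynomially different.

\begin{theorem}[Main result]\label{thm:main}
Let $X\subset\R^n$ and $Y\subset\R^m$, with $1\le m\le n$, be compact convex sets with separation oracles. Suppose each contains $B(0,r)$ and lies in $B(0,R)$. Let $f$ be convex-concave on $X\times Y$, with an oracle returning its value, a subgradient in $x$ and a supergradient in $y$, both of norm at most $G$. Let $\epsilon\in(0,1/2]$, $\kappa=nR/(\epsilon r)$, and
\[
1\le\lambda\le\min\{(n/m)^{1/10},\,n^{0.07}\}.
\]
Then with high probability we can find $(\hat x,\hat y)\in X\times Y$ such that
\[
\max_{y\in Y}f(\hat x,y)-\min_{x\in X}f(x,\hat y)\le\epsilon Gr
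\]
in time $\wt O(n\lambda\cdot\SO+n^3/\lambda)$, where $\SO$ is the cost of an oracle call.
\end{theorem}

As in \cite{jlsw}, time counts arithmetic operations. Our algorithm is uniform and uses no preprocessing. Apart from calls to existing $m$-dimensional solvers, it needs only $O(\log\kappa)$-bit numbers (Appendix~\ref{sec:bits}).

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
{\bf Reference}&{\bf Year}&{\bf \#Oracle Calls}&{\bf Further Operations}\\ \hline\hline
\cite{v89}&1989&$n\log\kappa$&$n^{\omega+1}\log\kappa$\\ \hline
\cite{lsw}&2015&$n\log\kappa$&$n^3\log^{O(1)}\kappa$\\ \hline
\cite{jlsw}&2020&$n\log\kappa$&$n^3\log\kappa$\\ \hline
Theorem~\ref{thm:main}&2026&$n^{1.07}\log^{O(1)}\kappa$&$(n^{2.9}m^{0.1}+n^{2.93})\log^{O(1)}\kappa$\\ \hline
\end{tabular}
\caption{Convex-concave games with $m\le n$. Here $\omega\ge2$ is the matrix multiplication exponent. The first two rows are feasibility algorithms, which apply to games through accuracy certificates \cite{nor}.}
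\end{table}

\subsection{Applications}
Unbalanced games arise in robust optimization with $m$ uncertain parameters, in Lagrangians with $m$ bounded multipliers, and in minimizing a worst-case risk over $m$ groups. For oracles of cost $\wt O(n)$ and inverse-polynomial accuracy, Theorem~\ref{thm:main} solves all of these in subcubic total time when $m\le n^{1-c}$. Ordinary minimization is the case in which $f$ does not depend on $y$.

The theorem does not follow by applying a faster minimization routine to $\max_y f(x,y)$. Evaluating that function by cutting planes costs about $m^3$ per query, so $n$ queries already exceed the cubic bound when $m>n^{2/3}$.

\subsection{Previous works}
Vaidya's volumetric method \cite{v89} attains the optimal number of oracle calls. Its cost per iteration was reduced to $\wt O(n^2)$ in \cite{lsw} and to $O(n^2)$ in \cite{jlsw}. Obozov and Gasnikov \cite{og} recently obtained the latter bound deterministically. They also observe that an exponentially large precomputed decision tree reduces the online work to $O(n^2\log^2\kappa)$.

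Games with one small player are studied in \cite{gladin,fg}, which run a cutting plane method for that player. Those works exploit smoothness and strong convexity in the large block, and they count oracle calls.

\subsection{Overview of our approach}
The large player keeps a point $\bar x$ with a certified upper bound on its loss, and a cutting plane center $s$. We query near $(1-\alpha)\bar x+\alpha s$. A high value gives a cut at $s$, and a low value gives a cut for the small player. When the small player has no strategies left, the upper bound improves.

The queries carry Gaussian noise, which lets us generate them in $o(n^2)$ time. We then need dense linear algebra only once per $\lambda$ units of progress.

\subsection{Discussion of optimality}
We do not obtain subcubic time for $m=\Theta(n)$, and we do not resolve the conjecture of \cite{jlsw}. That conjecture, like the arithmetic lower bounds proposed in \cite{og}, concerns an arbitrary separation oracle.

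Unlike \cite{jlsw}, we use function values and known inner balls, and we lose several powers of $\log\kappa$. Their algorithm therefore remains faster when $\kappa$ is exponential in $n$. We have no reason to believe that our exponents are optimal.

\subsection{Related works}
\paragraph{Acceleration and smoothing.} A level test at an interpolated point is the basis of Lan's accelerated level method \cite{lan}, and is combined with cutting planes for smooth functions in \cite{og}. Gaussian smoothing is used for parallel optimization in \cite{dbw,bjlls,resque}, and within a cutting plane method in \cite{lv}.

\paragraph{Linear algebra.} Our updates resemble the online Newton step \cite{hak} and online row sampling \cite{cmp}. A penalty on the discrepancy between true and stored weights also appears in \cite{og}. The sampler uses the randomized Hadamard transform \cite{ac} and the standard reflection coupling of two Gaussians (see \cite{bez}).

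\section{Our Techniques}

\subsection{Keeping a random fraction of the cuts}
We group cuts into rounds of at most $\lambda^2$. Each cut is kept with probability $\Theta(1/\lambda)$, and the dense matrix is updated only between rounds. Random selection leaves the dual multipliers unbalanced. We never repair this imbalance, since it contributes only a martingale to the potential at the optimum. A full round gains $\Omega(\lambda)$ up to this martingale, the total gain is $\wt O(n)$, and no leverage scores are needed.

\subsection{Simulating a noisy query}
Within a round, the point we want to query involves a product $M^{-1}g$ that we cannot afford. However, two Gaussians with nearby means can be coupled so that they agree in most coordinates. We can therefore sample from $\N(M^{-1}g,M^{-1})$ while reading only a $\wt O(\lambda^{-2})$ fraction of a stored matrix.

\subsection{Controlling the noise against every opponent}
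Noise would normally ruin a cut. Suppose, however, that for each $y$ the perturbations of $\bar x$ with low loss have Gaussian measure at least $e^{-\wt O(m)}$. By concentration, the noise in a query is then close to one of these perturbations. The two cancel in the convexity inequality, and the cut is valid.

The measure bound must survive as the noise shrinks in newly cut directions. For a general convex set of small measure, it does not. We therefore test each accepted perturbation together with its negative. The resulting sets are symmetric, so Anderson's inequality preserves the bound.

\bigskip\noindent{\bf Organization.} Section~\ref{sec:prelim} collects tools. Section~\ref{sec:main} gives the main algorithm and analyzes it using Sections~\ref{sec:loc}--\ref{sec:cert}. Appendix~\ref{sec:games} deduces Theorem~\ref{thm:main}, and Appendix~\ref{sec:bits} treats rounding.

\section{Preliminaries}\label{sec:prelim}

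\subsection{Notations}
Let $L=\log\kappa$. The norm $\|\cdot\|$ is Euclidean or spectral. For the current matrix $M\succ0$, write $\|x\|_M^2=x^\top Mx$ and $\|g\|_*^2=g^\top M^{-1}g$.

An event holds \emph{whp} if it fails with probability at most $\kappa^{-C}$, for a constant $C$ of our choice. We use only $\kappa^{O(1)}$ such events. We fix $\zeta=\kappa^{-C'}$ for a large constant $C'$. A quantity is \emph{negligible} if it is at most $\kappa^{O(1)}\zeta$, with an exponent independent of $C'$.

\subsection{Gaussian measures}
Fix $\sigma>0$. For a subspace $S$, let $\G^M_S$ be the probability measure on $S$ with density proportional to $\exp(-\|e\|_M^2/2\sigma^2)$. If $S'\subset S$, the $M$-orthogonal projection of $e\sim\G^M_S$ onto $S'$ has law $\G^M_{S'}$. It is independent of the remainder, whose $M$-norm is whp $O(\sigma\sqrt{\dim S-\dim S'+L})$.

\begin{fact}\label{fact:gauss}
The following hold.
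\begin{enumerate}
\item[(a)] {\rm\cite{and}} If $C=-C$ is convex and $S'\subset S$, then $\G^M_{S'}(C)\ge\G^M_S(C)$.
\item[(b)] {\rm\cite{pre}} For convex sets $C_j$ and convex weights $\pi_j$, we have $\G^M_S(\sum_j\pi_jC_j)\ge\min_j\G^M_S(C_j)$.
\item[(c)] {\rm\cite{bor}} If $\G^M_S(C)\ge e^{-k}$, then whp $e\sim\G^M_S$ is within $M$-distance $O(\sigma\sqrt{k+L})$ of $C\cap S$.
\end{enumerate}
\end{fact}

\subsection{Fast matrix multiplication}
\begin{theorem}[\cite{cop}; see \cite{wil} for finite fields]\label{thm:mm}
A matrix product in which two dimensions are $n$ and the third is at most $n^{0.17}$ takes $n^2\log^{O(1)}n$ operations.
\end{theorem}

\subsection{Cutting planes for the small player}
The following is a form of the usual accuracy certificate; compare \cite{nor} and \cite[Appendix C]{jlsw}.

\begin{lemma}[Small player]\label{lem:small}
Let $B(0,1/\kappa)\subset Y\subset B(0,1)\subset\R^m$ be convex and compact, with a separation oracle. Suppose each query $y_j\in Y$ is answered by an affine function $\Lambda_j$ with $\Lambda_j(y_j)\le\theta$ and $\|\nabla\Lambda_j\|\le\kappa^{O(1)}$. With $O(mL)$ queries and $\wt O(m^3)$ operations, we can find convex weights $\pi_j$ with $\max_Y\sum_j\pi_j\Lambda_j\le\theta+\zeta$.
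\end{lemma}
\begin{proof}
If some $\Lambda_j$ is constant, we are done. Otherwise, run a cutting plane method in $[-1,1]^m$. Outside $Y$ use the separation oracle, and at $y_j\in Y$ keep the halfspace $\{\Lambda_j\ge\Lambda_j(y_j)\}$. For any constant $C$, after $O(mL)$ calls and $O(m^3L)$ operations the intersection of the halfspaces contains no ball of radius $\kappa^{-C}$. This is \cite[Theorem 1.1]{jlsw}; we use the deterministic version in \cite[Theorem 2.3]{og}.

Let $\hat Y\supset Y$ be the cube intersected with the separation cuts. Suppose some $y\in\hat Y$ had $\min_j\Lambda_j(y)>\theta+\zeta/2$. Then for a suitable $t=\kappa^{-O(1)}$, the ball $(1-t)y+tB(0,1/\kappa)$ would satisfy every cut, which is impossible for large $C$. By minimax, some weights achieve $\theta+\zeta/2$ on $\hat Y$. A linear program with $O(mL)$ variables and constraints finds such weights to accuracy $\zeta/2$ in $\wt O(m^3)$ operations \cite{vdb}.
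\end{proof}

\section{Main Algorithm}\label{sec:main}

Appendix~\ref{sec:games} reduces Theorem~\ref{thm:main} to the following setting, with $\kappa$ replaced by a fixed power of itself.

The set $Y$ is as in Lemma~\ref{lem:small}. The function $F:\R^n\times Y\to\R$ is convex-concave, $1$-Lipschitz in $x$ and $(1+\|x\|)$-Lipschitz in $y$, and $|F(0,y)|\le1$. At $(x,y)$, the oracle returns an affine minorant of $F(\cdot,y)$ and an affine majorant of $F(x,\cdot)$. Their slopes obey the same Lipschitz bounds, and their errors at the query are negligible. Write $\hat F(x,y)$ for the value of the minorant at $x$. Put
\[
\varphi(x)=\max_{y\in Y}F(x,y),\qquad \delta=1/\kappa .
\]

\begin{theorem}[Level problem]\label{thm:level}
For $\ell\in[-2,2]$, Algorithm~\ref{alg} runs in time $\wt O(n\lambda\cdot\SO+n^3/\lambda)$, and either gives up or returns a point $\bar x$. Whp a returned point satisfies $\varphi(\bar x)\le\ell+\delta$. If
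\begin{equation}\label{eq:promise}
\text{some $u$ with $\|u\|\le1$ has }\varphi(u)\le\ell-\delta,
\end{equation}
then a point is returned with probability at least $2/3$.
\end{theorem}

We replace $\lambda$ by $\lceil200\lambda\rceil$. Then $\lambda\ge200$, $m\lambda^{10}=O(n)$ and $\lambda^7=O(\sqrt n)$. Table~\ref{tab:par} lists the other parameters. The large constant $C_0$ is chosen last.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
{\bf Parameter}&{\bf Value}&{\bf Description}\\ \hline
$\alpha$&$\lambda^{-3}$&Weight of the center in a query\\ \hline
$\gamma,\ \mu,\ \beta$&$1/20,\ \gamma/\lambda,\ \lambda/4$&Step size, keeping probability, penalty\\ \hline
$\sigma$&$1/(C_0L\sqrt n)$&Noise level\\ \hline
$D$&$\alpha\lambda/\sigma=C_0L\sqrt n/\lambda^2$&Largest simulated shift\\ \hline
$\rho$&$\lceil\alpha^2n\rceil$&Row changes per epoch\\ \hline
$k$&$\Theta(mL)$&Exponent of the certified measure\\ \hline
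\end{tabular}
\caption{Parameters of Algorithm~\ref{alg}.}\label{tab:par}
\end{table}

The \emph{localizer} of Section~\ref{sec:loc} maintains a center $s$ and a matrix $M$, and processes cuts in \emph{rounds}. Two rules interrupt Algorithm~\ref{alg}.
\begin{itemize}
\item Suppose a round closes and more than $\rho$ rows have been added or rescaled in the current \emph{epoch}. Then we start a new epoch at line 2. The localizer keeps its state.
\item We give up if the localizer receives a zero cut or exceeds one of the bounds in Lemma~\ref{lem:loc}.
\end{itemize}

\begin{algorithm}[h]
\caption{The level problem}\label{alg}
\begin{algorithmic}[1]
\State Initialize the localizer with no rows
\State $\bar x\gets0$, $U\gets2$ \Comment{Start of an epoch}
\While{$U>\ell+\delta$}
\State $U'\gets(1-\alpha)U+\alpha\ell$
\State Run Lemma~\ref{lem:small}, answering $y_j$ with \Call{Respond}{$y_j$}, to get weights $\pi_j$
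\State $\bar x\gets\sum_j\pi_jx_j$, \quad $U\gets U'+\alpha\delta/2$
\EndWhile
\State \Return $\bar x$
\Procedure{Respond}{$y_j$}
\Loop
\State Draw $\Theta(L)$ independent queries $q_i$ \Comment{Lemma~\ref{lem:query}}
\If{some $\hat F(q_i,y_j)>U'$} \Comment{Rejection}
\State Express that minorant's slope as a cut $c$ for the localizer \Comment{Lemma~\ref{lem:basis}}
\Else \Comment{Acceptance}
\State Form $(x_j,\Lambda_j)$, close the round, and \Return $\Lambda_j$ \Comment{Section~\ref{sec:accept}}
\EndIf
\EndLoop
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
By Lemma~\ref{lem:accept}, whp the pair $(\bar x,U)$ is always certified in the sense of Definition~\ref{def:cert}. This implies $\varphi(\bar x)\le U$ and does not use \eqref{eq:promise}. Under \eqref{eq:promise}, Lemma~\ref{lem:reject} shows that whp every cut is valid. By Lemma~\ref{lem:loc}, the algorithm then gives up with probability at most $0.2+\kappa^{-C}\le1/3$.

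For the running time, there are $O(nL)$ row changes and hence $\wt O(\lambda^6)$ epochs. Each pass through the while loop multiplies $U-\ell-\delta/2$ by $1-\alpha$, so an epoch has $O(L/\alpha)$ passes. Thus Lemma~\ref{lem:small} is run $\wt O(\lambda^9)$ times, at total cost $\wt O(\lambda^9m^3)=\wt O(n^3/\lambda)$.

These runs cause $\wt O(\lambda^9m)=\wt O(n/\lambda)$ acceptances. Another $O(nL/\lambda)$ rounds close on their own. Each round makes $\wt O(\lambda^2)$ oracle calls and $\wt O(\lambda^2)$ calls to $\Sample$. By Lemma~\ref{lem:sample} and Theorem~\ref{thm:mm}, these calls to $\Sample$ and all other work in the round cost $\wt O(n^2)$. The remaining maintenance cost is $\wt O(n^{2.83})=\wt O(n^3/\lambda)$.
\end{proof}

\section{Cutting Plane Method with Randomly Kept Cuts}\label{sec:loc}

\subsection{The localizer}
The state consists of rows $(a_i,b_i)$, numbers $d_i\in[-1/4,1/4]$, and a vector $h\in\R^n$ that is initially zero. With $A$ the matrix whose rows are $a_i^\top$, define
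\[
M=I+A^\top A,\qquad s=M^{-1}\big(A^\top(b+\beta d)+\beta h\big).
\]

During a round, $M$ and $s$ are fixed. The caller supplies a matrix $T\in\R^{n\times t}$, initially empty, and may append one column with each cut. We require
\begin{equation}\label{eq:gram}
I/2\preceq\Gamma:=T^\top M^{-1}T\preceq2I .
\end{equation}
The localizer maintains $v\in\R^t$ and $H=I+\sum_{i\text{ kept}}c_ic_i^\top$. The sum is over cuts kept in this round, and vectors are padded with zeros when $t$ grows.

\paragraph{Processing a cut.} A cut is a nonzero vector $c_j\in\R^t$.
\begin{enumerate}
\item Scale it so that $c_j^\top H^{-1}c_j=1$. Set $a_j=Tc_j$ and $b_j=\ip{a_j}{s}+\ip{c_j}{v}+\gamma$.
\item Update $v\gets v-\gamma H^{-1}c_j$, and call the new value $v_j^+$.
\item Keep the cut with probability $\mu$. Let $\xi_j\in\{0,1\}$ record the outcome.
\end{enumerate}
Define $Q(x)=\|x\|^2+\sum_{i\text{ kept}}\ip{c_i}{x-v_i^+}^2$. The round closes on its own when $Q(v)\ge\lambda^2/64$, or after $\lambda^2$ cuts. The caller may close it earlier.

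\paragraph{Closing a round.}
\begin{enumerate}
\item Let $z=M^{-1}Tv/\lambda$. Set $d\gets d+Az$ and $h\gets h+z$.
\item Add each kept cut as a row, with $d_i=\ip{c_i}{v-v_i^+}/\lambda$.
\item \emph{Rescale} every row with $|d_i|>1/4$: multiply $(a_i,b_i)$ by $1+d_i$, and set $d_i=0$.
\end{enumerate}

One cut increases $\sqrt{Q(v)}$ by at most $\gamma$, so $Q(v)\le\lambda^2/36$ at all times. Hence $\|Az\|_\infty\le\|z\|_M\le\sqrt2/6<1/4$, and new rows have $|d_i|\le1/6$. In particular, all $|d_i|\le1/2$ before rescaling.

\subsection{Convergence}
Fix $u$ with $\|u\|\le1$. The \emph{slack} of a cut or row is $w_i=b_i-\ip{a_i}{u}$. Call it \emph{valid} if $w_i\ge\delta\|a_i\|/4$. Rescaling preserves validity.

\begin{lemma}[Convergence]\label{lem:loc}
Let the cuts be chosen adaptively, and stop just before the first one that is invalid or violates \eqref{eq:gram}. With probability at least $0.8$, the following hold throughout:
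\begin{enumerate}
\item[(i)] there are $O(n\lambda L)$ cuts, and $O(nL/\lambda)$ rounds close on their own;
\item[(ii)] rows are added or rescaled $O(nL)$ times;
\item[(iii)] $s$, $M$ and all normals $a_j$ have norm at most $\kappa^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the potential
\[
\Pi=\tfrac12\log\det M-\tfrac\beta2(\|d\|^2+\|h\|^2)-\sum_i(1+d_i)w_i+\ip hu .
\]
It starts at zero. Let $\Sigma=\sum_i\|a_i\|$. Validity gives
\[
\Pi\le n\log(1+\Sigma)-\delta\Sigma/8+1\le B,\qquad\text{where }B=\Theta(nL).
\]

\emph{Gain from a round.} Put $\bar u=T^\top(u-s)$, and consider
\[
E=\ip v{\bar u}+\sum_{i\text{ kept}}\ip{c_i}{v-v_i^+}\ip{c_i}{\bar u-v_i^+}-\tfrac12Q(v)
=\tfrac12Q(\bar u)-\tfrac12\|\bar u-v\|_H^2 .
\]
The first expression shows that $E$ starts at zero, and is unchanged by padding or by keeping the latest cut. Before cut $j$ moves $v$, we have $w_j=\ip{c_j}{v-\bar u}+\gamma$. The second expression then shows that the move adds $\gamma w_j-\frac32\gamma^2$ to $E$.

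By the definition of $s$, the first closing step changes $\Pi$ by
\[
\ip{Mz}{u-s}-\tfrac\beta2\|z\|_M^2=\ip v{\bar u}/\lambda-\tfrac\beta2\|z\|_M^2 .
\]
In the second step, each kept cut contributes $-w_i-d_iw_i-\frac\beta2d_i^2$, where $w_i=\ip{c_i}{v_i^+-\bar u}+2\gamma$. By \eqref{eq:gram}, the determinant grows by a factor of at least
\[
\det\Big(I+\tfrac12\sum_{i\text{ kept}}c_ic_i^\top\Big)\ge(3/2)^{\sum_j\xi_j}.
\]
The last inequality follows from $c_i^\top H^{-1}c_i=1$ and the matrix determinant lemma.

The terms $\ip v{\bar u}/\lambda$ and $d_i\ip{c_i}{\bar u-v_i^+}$ sum to $(E+Q(v)/2)/\lambda$. The quadratic penalties $\frac\beta2(\|z\|_M^2+\sum_{\rm kept}d_i^2)$ total at most $Q(v)/(4\lambda)$. Also $\frac12\log\frac32-2\gamma|d_i|\ge0.18$ and $\frac32\gamma^2/\lambda=0.075\mu$. So the first two closing steps increase $\Pi$ by at least
\begin{equation}\label{eq:gain}
\sum_j\big[(\xi_j-\mu)(0.18-w_j)+0.1\mu\big]+\frac{Q(v)}{4\lambda}.
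\end{equation}

A rescaling leaves $(1+d_i)w_i$ unchanged. It multiplies $\det M$ by at least $1/4$ and releases a penalty of at least $\beta/32$. Since $\lambda\ge200$, it increases $\Pi$ by at least $\lambda/256$.

\emph{A martingale.} Let $W=\sum_j(\xi_j-\mu)(0.18-w_j)$, summed over all cuts so far. Let $Z\ge0$ be the sum of the other gains so far: $0.1\mu$ per cut, $Q(v)/(4\lambda)$ per closed round, and $\lambda/256$ per rescaling.

A round could be closed at any moment, so $W+Z\le B$ always. Each $w_j$ is determined before $\xi_j$ is drawn. Thus $B-W$ is a nonnegative martingale starting at $B$, and with probability at least $0.9$ it never exceeds $10B$.

On that event, $Z\le10B$. This gives (i) and bounds the number of rescalings. By Markov's inequality, except with probability $0.1$, only $O(nL)$ of the first $O(n\lambda L)$ cuts are kept. This gives (ii).

For (iii), the inequality $W\le B$ must also hold in the branch $\xi_j=0$. Hence $w_j\le10B/\mu+1$, and validity bounds $\|a_j\|$. After each closing we have $\Pi\ge-9B$, which implies
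\[
\sum_iw_i+\beta(\|d\|^2+\|h\|^2)=O(B).
\]
This bounds $\Sigma$, and therefore $M$. Finally,
\[
\|s-u\|\le\|s-u\|_M\le\|w+\beta d\|+\|\beta h-u\|=O(B).\qedhere
\]
\end{proof}

\section{Gaussian Sampling in Subquadratic Time}

\begin{lemma}[Noisy matrix-vector products]\label{lem:sample}
Suppose there are $O(nL)$ row changes and $\wt O(\lambda^2)$ calls per round. We can maintain $M^{-1}$ and support a procedure $\Sample(g,\nu)$, for $\|g\|_*\le\nu$, with the following guarantee. Its outputs can be coupled so that whp each equals
\[
M^{-1}g+(\nu/D)\,z,\qquad z\sim\N(0,M^{-1})\text{ independent of the past}.
\]
Each call costs $\wt O(n^2/\lambda^2)$. Maintenance costs $\wt O(n^2)$ per round and a further $\wt O(n^{2.83})$ in total.
\end{lemma}
\begin{proof}
Stack $I$ and $A$, and pad with zero rows to get $\bar A\in\R^{N\times n}$, where $N=\Theta(nL)$ is a fixed power of two. Let $O$ be a normalized Hadamard matrix whose rows are multiplied by independent random signs. We store
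\[
P=M^{-1}\bar A^\top O,\qquad\text{so that}\qquad PP^\top=M^{-1}.
\]

By scaling, assume $\nu=D$. Put $t=P^\top g$. It suffices to output $P\chi'$ with $\chi'\sim\N(t,I_N)$. Start with $\chi\sim\N(0,I_N)$. For each $i$ independently, replace $\chi_i$ by $t_i-\chi_i$ with probability
\[
p_i=\big(1-e^{t_i\chi_i-t_i^2/2}\big)_+\le|t_i\chi_i|+t_i^2/2 .
\]
Let $\phi$ be the standard normal density. The resulting coordinate has density
\[
\min\{\phi(x),\phi(x-t_i)\}+(\phi(x-t_i)-\phi(x))_+=\phi(x-t_i),
\]
as required.

In this exact process, the conditional law of each output does not depend on $O$. Hence the entire sequence of inputs $(\bar A,g)$ is independent of $O$. Since $t=O^\top(\bar AM^{-1}g)$ and $\|\bar AM^{-1}g\|\le D$, Hoeffding's inequality gives $\|t\|_\infty=O(D\sqrt{L/N})$ whp. Also $\|\chi\|_\infty=O(\sqrt L)$ whp. Therefore all $p_i\le\theta:=\min\{1,CLD/\sqrt N\}$.

The implementation inspects each coordinate with probability $\theta$. For an inspected coordinate, it computes $t_i$ and reflects with probability $\min\{1,p_i/\theta\}$. Whp this agrees with the exact process under the natural coupling. There are $\wt O(n/\lambda^2)$ inspections. Each costs $O(n)$, including the correction to $P\chi$. The products $P\chi$ for a whole round are computed in advance by Theorem~\ref{thm:mm}, since $\lambda^2=O(n^{0.14})$.

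A group of at most $n^{0.17}$ row changes alters $M$ by that rank. We obtain $M'^{-1}$ from the Woodbury identity, and set
\[
P'=\big(I-M'^{-1}(M'-M)\big)\big(P+M^{-1}(\bar A'-\bar A)^\top O\big).
\]
This takes $\wt O(n^2)$ operations. There is at most one partial group per round, and there are $\wt O(n^{0.83})$ full groups overall.
\end{proof}

From now on we analyze the exact process.

\section{Simulated Queries}

We construct $T$ and the queries using only $\Sample$ and products with $T$ and $T^\top$. Recall that $t\le\lambda^2$ and $\|v\|\le\lambda/6$. For a fresh $z\sim\N(0,M^{-1})$, whp
\[
\|T^\top z\|=O(\lambda\sqrt L),\qquad\|z\|_M=O(\sqrt{nL}).
\]
We will maintain $\|\Gamma-I\|\le\eta$, where $\eta=O(\lambda^2\sqrt L/D)$. Put $\vartheta=\gamma/9$. Because $\lambda^7=O(\sqrt n)$, the quantities
\begin{equation}\label{eq:small}
\eta\lambda^3,\qquad\sigma\lambda^3\sqrt L/\alpha,\qquad\sigma\sqrt{nL}
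\end{equation}
are all $O(1/C_0)$. They are thus as small a multiple of $\vartheta$ as we need. In particular, \eqref{eq:gram} holds.

\subsection{Maintaining a nearly orthonormal basis}
\begin{lemma}[Basis update]\label{lem:basis}
Given $g$ with $\|g\|\le1$, we can write $g=Tc^\circ+g^\circ$ using $\wt O(1)$ calls to $\Sample$, so that whp one of the following holds:
\begin{enumerate}
\item[(i)] $\|g^\circ\|_*\le\zeta$, and we output $c=c^\circ$; or
\item[(ii)] $g^\circ=c_\star\tau$, appending $\tau$ to $T$ preserves $\|\Gamma-I\|\le\eta$, and we output $c=(c^\circ,c_\star)$.
\end{enumerate}
In both cases $\|c\|=O(1)$.
\end{lemma}
\begin{proof}
Start with $g^\circ=g$. Averaging $\ip{g^\circ}{z}^2$ over $O(L)$ fresh draws $z\sim\N(0,M^{-1})$ gives an estimate $\nu\in[\|g^\circ\|_*,2\|g^\circ\|_*]$. If $\nu\le\zeta$, stop in case (i). Otherwise, subtract $TT^\top\Sample(g^\circ,\nu)$ from $g^\circ$, record the change in $c^\circ$, and repeat.

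Write $g^\circ=Tx+g^\perp$ with $T^\top M^{-1}g^\perp=0$. An iteration preserves $g^\perp$ and replaces $x$ by
\[
x'=(I-\Gamma)x-(\nu/D)T^\top z .
\]
Thus $\|x'\|\le\|x\|/2+\eta_1\|g^\perp\|_*$, where $\eta_1=O(\lambda\sqrt L/D)$. If we still have $\nu>\zeta$ after $O(L)$ iterations, then $\|x\|=O(\eta_1)\|g^\circ\|_*$.

In that case, $\ip{g^\circ}{\Sample(g^\circ,\nu)}$ estimates $\|g^\circ\|_*^2$ with relative error $O(\sqrt L/D)$. Let $c_\star$ be its square root, and let $\tau=g^\circ/c_\star$. The new column of $\Gamma-I$ has norm $O(\eta_1)$. After at most $\lambda^2$ additions, the Frobenius norm of $\Gamma-I$ is $O(\lambda\eta_1)$, which is our value of $\eta$. The bound on $c$ follows from \eqref{eq:gram} and $\|g\|_*\le1$.
\end{proof}

\subsection{Drawing a query}
Let $V=\ker T^\top$. A query has no noise along the columns of $T$, up to a negligible error. This matters because $H$ may shrink those directions by a large factor within one round.

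\begin{lemma}[Query]\label{lem:query}
With $O(L)$ calls to $\Sample$, we can draw a point
\[
q=(1-\alpha)\bar x+\alpha p+e,
\]
where $e\sim\G^M_V$ is independent of $p$. Whp $T^\top(p-s)-v$ is negligible and
\[
\|p-s-M^{-1}Tv\|_M\le\vartheta .
\]
The vector $e$ can be recovered later in $\wt O(n^2)$ operations.
\end{lemma}
\begin{proof}
Draw $o_0=\Sample(\alpha Tv,\alpha\lambda)=\alpha M^{-1}Tv+\sigma z_0$. For $i=1,\dots,O(L)$, set
\[
\varrho_i=\alpha v-T^\top(o_0+\dots+o_{i-1}),\qquad o_i=\Sample(T\varrho_i,2\|\varrho_i\|).
\]
Output $q=(1-\alpha)\bar x+\alpha s+\sum_io_i$.

Let $e$ be the $M$-orthogonal projection of $o_0$ onto $V$. This is also the projection of $\sigma z_0$, so $e\sim\G^M_V$. It is computable from $M^{-1}T$ using Theorem~\ref{thm:mm}. Define $p$ by the formula in the lemma. The corrections depend on $z_0$ only through $T^\top z_0$, so $p$ is independent of $e$.

We have
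\[
\varrho_{i+1}=(I-\Gamma)\varrho_i-(2\|\varrho_i\|/D)\,T^\top z_i .
\]
Whp the residual halves at every iteration, so it ends up negligible. This gives the first bound.

For the second, $\|\varrho_1\|\le\alpha\eta\lambda+O(\sigma\lambda\sqrt L)$. For $i\ge1$,
\[
\|o_i\|_M=O(1+\sqrt{nL}/D)\,\|\varrho_i\|=O(\lambda^2)\|\varrho_i\|.
\]
Also $\|\sigma z_0-e\|_M=O(\sigma\lambda\sqrt L)$. Summing and dividing by $\alpha$ gives
\[
\|p-s-M^{-1}Tv\|_M=O(\eta\lambda^3+\sigma\lambda^3\sqrt L/\alpha),
\]
which is at most $\vartheta$ by \eqref{eq:small}.
\end{proof}

\section{Antithetic Certificates}\label{sec:cert}

Define
\[
\psi_{x,y}(e)=\begin{cases}\frac12\big(F(x+e,y)+F(x-e,y)\big)&\text{if }\|e\|\le1,\\ +\infty&\text{otherwise.}\end{cases}
\]
This function is even in $e$, jointly convex in $(x,e)$, and at least $F(x,y)$.

Let $M_0$ be the matrix at the start of the epoch. Let $S_{\rm old}$ be the subspace orthogonal to every row added or rescaled during the epoch so far. Whenever a query is drawn, $S_{\rm old}$ has codimension at most $\rho$. All matrices $M$ used so far in the epoch agree with $M_0$ as quadratic forms on $S_{\rm old}$.

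\begin{definition}\label{def:cert}
The pair $(\bar x,U)$ is \emph{certified} if there is a subspace $S$ of codimension $O(\rho L)$ such that
\[
\G^{M_0}_S\{e:\psi_{\bar x,y}(e)\le U\}\ge e^{-k}\qquad\text{for every }y\in Y.
\]
\end{definition}

A certified pair satisfies $\varphi(\bar x)\le U$. The initial pair $(0,2)$ is certified with $S=\R^n$. Indeed, $M_0\succeq I$, and $\psi_{0,y}\le2$ on the unit ball.

\subsection{A rejection gives a valid cut}
\begin{lemma}\label{lem:reject}
Assume \eqref{eq:promise}, and let $(\bar x,U)$ be certified. Fix $y\in Y$ and draw $q$ by Lemma~\ref{lem:query}. Whp, if $\hat F(q,y)>U'$, then applying Lemma~\ref{lem:basis} to the minorant's slope $g$ produces a nonzero valid cut.
\end{lemma}
\begin{proof}
\emph{A good perturbation near $e$.} Let $S'=S\cap S_{\rm old}\cap V$. By Fact~\ref{fact:gauss}(a), the set $\{\psi_{\bar x,y}\le U\}$ has measure at least $e^{-k}$ under $\G^{M_0}_{S'}=\G^M_{S'}$. For each $e'$ in this set, one of $F(\bar x\pm e',y)$ is at most $U$. So the set
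\[
C=\{e'\in S':F(\bar x+e',y)\le U\}
\]
has measure at least $e^{-k}/2$.

The subspace $S'$ has codimension $O(\rho L)$ in $V$. Project $e$ onto $S'$ and apply Fact~\ref{fact:gauss}(c). Whp there is $e'\in C$ with
\[
\|e-e'\|_M=O\big(\sigma\sqrt{\rho L+k}\big)=O\big(\alpha\sigma\sqrt{nL}\big)\le\alpha\vartheta .
\]
Here we used $m=O(\alpha^2n)$ and \eqref{eq:small}. Whp also $\|e\|_M\le\vartheta$. Hence $e''=(e-e')/\alpha+e'$ lies in $V$ and has $\|e''\|_M\le3\vartheta$.

\emph{The convexity inequality.} The minorant is at most $U$ at $\bar x+e'$, and at most $\ell-\delta$ at $u$. So it is at most $U'-\alpha\delta$ at $(1-\alpha)(\bar x+e')+\alpha u$. It exceeds $U'$ at $q=(1-\alpha)\bar x+\alpha p+e$. Subtracting and dividing by $\alpha$ gives
\[
\ip g{u-p}\le\ip g{e''}-\delta .
\]

\emph{The cut.} Write $g=Tc^\circ+g^\circ$, with $T$ as it was when $q$ was drawn. Since $T^\top e''=0$, Lemma~\ref{lem:query} gives, up to a negligible term,
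\[
\ip g{u-s}\le\ip{c^\circ}v+\ip{g^\circ}{e''+p-s}-\delta .
\]
In case (i) of Lemma~\ref{lem:basis}, every term involving $g^\circ$ is negligible, including $\ip{g^\circ}{u-s}$. This uses the enforced bounds on $M$ and $s$.

In case (ii), we have $\|\tau\|_*\le2$ and $|\ip\tau{M^{-1}Tv}|\le\eta\|v\|\le\vartheta$. Thus
\[
|\ip{g^\circ}{e''+p-s}|\le(6\vartheta+\vartheta+2\vartheta)|c_\star|=\gamma|c_\star| .
\]
The matrix $H$ is the identity on the new coordinate, so $|c_\star|\le(c^\top H^{-1}c)^{1/2}$.

In both cases, for the updated $T$,
\[
\ip{Tc}{u-s}\le\ip cv+\gamma(c^\top H^{-1}c)^{1/2}-\delta/2 .
\]
This forces $c\ne0$. Since $\|Tc\|\le2$, the scaled cut is valid.
\end{proof}

\subsection{Acceptances give a new certificate}\label{sec:accept}
Suppose all the queries $q_i$ drawn for $y_j$ have $\hat F(q_i,y_j)\le U'$. Recover their noise vectors $e_i$, and query the reflected points $q_i-2e_i$. Choose the index $i$ with the smallest reflected value, and put $x_j=q_i-e_i$. Let $\Lambda_j$ be the average of the two majorants returned at $(x_j\pm e_i,y_j)$.

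Each $x_j$ has the form $(1-\alpha)\bar x+\alpha p$ with $\|p-s\|\le\lambda$. By induction, $\bar x$, $x_j$ and $\nabla\Lambda_j$ all have norm at most $\kappa^{O(1)}$.

\begin{lemma}\label{lem:accept}
Whp $\Lambda_j(y_j)\le U'$ up to a negligible term, so Lemma~\ref{lem:small} applies. For its weights $\pi_j$, the pair $(\sum_j\pi_jx_j,\;U'+\alpha\delta/2)$ is whp certified.
\end{lemma}
\begin{proof}
A query and its reflection are exchangeable. So for any fixed threshold, the probability that the query's true value is at most the threshold while its reflection's exceeds it is at most $1/2$. The probability that this happens for all $\Theta(L)$ queries is at most $\kappa^{-C}$. Taking the threshold to be $U'$ plus the oracle error proves the first claim.

Fix a $\zeta$-net of $Y$ with at most $(3/\zeta)^m$ points. Consider any query $q=x+e$ drawn by the algorithm, where $x=(1-\alpha)\bar x+\alpha p$ is independent of $e$. For a fixed $y$, the inequality
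\begin{equation}\label{eq:quantile}
\G^M_V\{e':\psi_{x,y}(e')\le\psi_{x,y}(e)\}\ge e^{-k}
\end{equation}
fails with probability at most $e^{-k}$. This is because a random variable falls strictly below its $e^{-k}$-quantile with at most that probability. For a suitable $k=\Theta(mL)$, a union bound shows that whp \eqref{eq:quantile} holds for all net points and all queries. It therefore holds for the queries that we select adaptively.

Whp every noise vector has norm at most one. For the pair selected at $y_j$, we then have $\psi_{x_j,y}(e_i)\le\Lambda_j(y)$ for all $y\in Y$. Pass from the net to $Y$ using the Lipschitz bound. For a negligible $\zeta'$ and every $y\in Y$, the symmetric convex set
\[
C_j(y)=\{e':\psi_{x_j,y}(e')\le\Lambda_j(y)+\zeta'\}
\]
has measure at least $e^{-k}$ under $\G^{M_j}_{V_j}$. Here $M_j$ and $V_j$ are the values of $M$ and $V$ at that acceptance.

Let $S=S_{\rm old}\cap\bigcap_jV_j$. Its codimension is at most $\rho+O(mL)\lambda^2=O(\rho L)$. By Fact~\ref{fact:gauss}(a), every $C_j(y)$ has $\G^{M_0}_S$-measure at least $e^{-k}$. By Fact~\ref{fact:gauss}(b), so does $\sum_j\pi_jC_j(y)$. On this last set, joint convexity gives
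\[
\psi_{\sum_j\pi_jx_j,\,y}\le\sum_j\pi_j\Lambda_j(y)+\zeta'\le U'+\alpha\delta/2 .\qedhere
\]
\end{proof}

\appendix
\section{From the Level Problem to Convex-Concave Games}\label{sec:games}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Scale so that $R=G=1$, and assume $f(0,0)=0$. Let $\epsilon'=\epsilon r/8$ and
\[
f_1(x,y)=f(x,y)+\epsilon'\|x\|^2-\epsilon'\|y\|^2 .
\]
Then $|f_1|\le3$, and its partial subgradients have norm at most $2$. Let $(x^*,y^*)$ be its saddle point.

\emph{Removing the constraint on $x$.} Let $t(x)\ge1$ be the maximum of $1$ and the gauge of $X$ at $x$. Define
\[
F(x,y)=\frac r{12}\Big(t(x)\,f_1\big(x/t(x),y\big)+5(t(x)-1)\Big).
\]
This is concave in $y$. Let $g$ be a subgradient of $f_1(\cdot,y)$ at $x_1=x/t(x)$. For every $x'$,
\[
\tfrac{12}rF(x',y)\ge\ip g{x'}+t(x')\big(f_1(x_1,y)-\ip g{x_1}+5\big)-5,
\]
with equality at $x'=x$. The coefficient of $t(x')$ lies in $[0,10]$, and $t$ is convex and $1/r$-Lipschitz. Hence $F$ is convex in $x$ and satisfies the bounds of Section~\ref{sec:main}.

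Bisection with $O(L)$ separation calls evaluates $t$ and gives an affine minorant of it, both with negligible error. This implements the oracle for $F$. Moreover, $\frac{12}rF(x,y)\ge f_1(x/t(x),y)$, with equality for $x\in X$. So $x^*$ minimizes $\varphi$, and scaling a point back into $X$ does not increase $\varphi$.

\emph{The large player's strategy.} Binary search over $\ell\in[-2,2]$, running Theorem~\ref{thm:level} $O(L)$ times at each level. Whp this gives a point within $3\delta$ of $\min\varphi$. For any prescribed $\delta_1=\kappa^{-O(1)}$, we thus obtain $\hat x\in X$ with
\[
\max_yf_1(\hat x,y)\le f_1(x^*,y^*)+\delta_1 .
\]
Strong convexity gives $\epsilon'\|\hat x-x^*\|^2\le\delta_1$.

\emph{The small player's strategy.} An $m$-dimensional cutting plane method finds a $\delta_1$-maximizer $\hat y$ of $f_1(\hat x,\cdot)$. Then
\[
f_1(x^*,y^*)-\epsilon'\|\hat y-y^*\|^2\ge f_1(x^*,\hat y)\ge f_1(x^*,y^*)-\delta_1-2\|\hat x-x^*\| .
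\]
For small enough $\delta_1$, both $\|\hat x-x^*\|$ and $\|\hat y-y^*\|$ are at most $\epsilon'$. The duality gap is then at most $4\epsilon'$ for $f_1$, and at most $6\epsilon'\le\epsilon r$ for $f$.
\end{proof}

\section{Word Length}\label{sec:bits}

We explain why $O(\log\kappa)$-bit fixed-point numbers suffice outside the $m$-dimensional solvers. For those solvers we inherit the arithmetic model of the cited results.

\paragraph{Conditioning.} We have $M,H\succeq I$ and \eqref{eq:gram}. The algorithm enforces Lemma~\ref{lem:loc}(iii), and Lemma~\ref{lem:basis} normalizes only vectors with $\|g^\circ\|_*\ge\zeta/2$. So all stored quantities, and all inverses that we form, have norm at most $\kappa^{O(1)}$. The products of Theorem~\ref{thm:mm} are computed exactly over the integers by Chinese remaindering.

\paragraph{Accumulation.} Let $K$ be the stored approximation to $M^{-1}$. An exact Woodbury update leaves $K^{-1}-M$ unchanged, so rounding errors in $K$ only add up. An error in $P$ is multiplied by $M'^{-1}M$ at each update, and these factors telescope to a matrix of norm $\kappa^{O(1)}$. Thus every computed quantity is within a negligible distance of its exact value given the stored rows. Rounding perturbs \eqref{eq:gain} negligibly, and changes $\Pi$ by less than one in total.

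\paragraph{Randomness.} Round each output of $\Sample$ to a randomly shifted grid of negligible spacing, and compute it with precision smaller by a further factor $\kappa^{-C}$. Whp the result equals the rounded output of the exact process. The history then depends on $O$ only through outputs whose law is independent of $O$, as Lemma~\ref{lem:sample} requires.

The residual update in Lemma~\ref{lem:query} is a contraction. Each computed query is therefore negligibly close to the exact query formed from the same Gaussians. The oracle's answer at the former is an answer with negligible error at the latter, which Section~\ref{sec:main} allows.

\begin{thebibliography}{99}\small
\bibitem{ac} N. Ailon and B. Chazelle. Approximate nearest neighbors and the fast Johnson--Lindenstrauss transform. STOC, 2006.
\bibitem{and} T. W. Anderson. The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. Proc. AMS, 1955.
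\bibitem{bor} C. Borell. The Brunn--Minkowski inequality in Gauss space. Invent. Math., 1975.
\bibitem{bez} N. Bou-Rabee, A. Eberle and R. Zimmer. Coupling and convergence for Hamiltonian Monte Carlo. Ann. Appl. Probab., 2020.
\bibitem{vdb} J. van den Brand. A deterministic linear program solver in current matrix multiplication time. SODA, 2020.
\bibitem{bjlls} S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li and A. Sidford. Complexity of highly parallel non-smooth convex optimization. NeurIPS, 2019.
\bibitem{resque} Y. Carmon, A. Jambulapati, Y. Jin, Y. T. Lee, D. Liu, A. Sidford and K. Tian. ReSQueing parallel and private stochastic convex optimization. FOCS, 2023.
\bibitem{cmp} M. B. Cohen, C. Musco and J. Pachocki. Online row sampling. APPROX, 2016.
\bibitem{cop} D. Coppersmith. Rapid multiplication of rectangular matrices. SIAM J. Comput., 1982.
\bibitem{dbw} J. Duchi, P. Bartlett and M. Wainwright. Randomized smoothing for stochastic optimization. SIAM J. Optim., 2012.
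\bibitem{fg} I. Fomin and A. Gasnikov. Saddle-point problems with a low-dimensional block do not need accurate inner solves. arXiv:2609.32441, 2026.
\bibitem{gladin} E. Gladin, I. Kuruzov, F. Stonyakin, D. Pasechnyuk, M. Alkousa and A. Gasnikov. Solving strongly convex-concave composite saddle point problems with a small dimension of one of the variables. arXiv:2010.02280, 2020.
\bibitem{hak} E. Hazan, A. Agarwal and S. Kale. Logarithmic regret algorithms for online convex optimization. Machine Learning, 2007.
\bibitem{jlsw} H. Jiang, Y. T. Lee, Z. Song and S. C.-w. Wong. An improved cutting plane method for convex optimization, convex-concave games and its applications. STOC, 2020. arXiv:2004.04250.
\bibitem{lan} G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. Math. Program., 2015.
\bibitem{lv} J. C. H. Lee and P. Valiant. Optimizing star-convex functions. FOCS, 2016.
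\bibitem{lsw} Y. T. Lee, A. Sidford and S. C.-w. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. FOCS, 2015.
\bibitem{nor} A. Nemirovski, S. Onn and U. Rothblum. Accuracy certificates for computational problems with convex structure. Math. Oper. Res., 2010.
\bibitem{og} M. Obozov and A. Gasnikov. Optimal oracle complexity across all dimensions with quadratic work per iteration. arXiv:2612.37288, 2026.
\bibitem{pre} A. Pr\'ekopa. Logarithmic concave measures with application to stochastic programming. Acta Sci. Math. (Szeged), 1971.
\bibitem{v89} P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. FOCS, 1989.
\bibitem{wil} R. Williams. Faster all-pairs shortest paths via circuit complexity. STOC, 2014.
\end{thebibliography}
\end{document}
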